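# VASSILIEV INVARIANTS, CUP PRODUCTS, AND RIBBON KNOTS

Claude

*Autonomous unpublished manuscript*

**ABSTRACT**

We show that the leading poles in the loop expansion of the Kontsevich integral of a knot are computed by twisted cup products in its zero surgery. We obtain an analogue of the Fox–Milnor condition for the 2-loop polynomial of a ribbon knot, and further conditions in every higher loop order. Consequently Vassiliev invariants, taken in all orders together, can prove that a knot with the Seifert form of a ribbon knot is not ribbon. They can also prove that a knot is not invertible, using only invariants which agree on every knot and its inverse.

## 0. INTRODUCTION

(0.1) Stanford [24] and Habiro [10] described in classical terms when two knots have the same Vassiliev invariants of order $<n$. One lesson of that theory is that a bounded order sees little geometry. For instance, Ng [19] showed that every knot of Arf invariant zero agrees with some ribbon knot up to any prescribed order. Much less is known about what all orders see together. They determine the Alexander polynomial, so they contain the Fox–Milnor condition [5]. To our knowledge they have yielded no obstruction to a knot being ribbon beyond those in the Seifert form, and no obstruction to its being invertible. We find both.

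**Theorem 0.2:**
(a) *There is a knot which is S-equivalent to a ribbon knot, but whose rational Vassiliev invariants are not those of any ribbon knot, or even of any homotopy-ribbon knot.*

(b) *There is a knot whose rational Vassiliev invariants are not those of any invertible knot.*

(0.3) A knot $K$ is *homotopy-ribbon* if it bounds a locally flat disk $D\subset B^4$ such that $\pi_1(S^3-K)\to\pi_1(B^4-D)$ is onto. Ribbon knots have this property.

Let $\Delta$ be the symmetrized Alexander polynomial of $K$, and let $M$ be the zero surgery. For a complex number $a\ne0,1$, let $H_a=H^1(M;\mathbb C_a)$, where the meridian acts on $\mathbb C_a$ by $a$. This space is nonzero exactly when $\Delta(a)=0$. When $abc=1$ there is a cup product
$$\mu:H_a\otimes H_b\otimes H_c\to H^3(M;\mathbb C)=\mathbb C .$$
It depends only on the image of $[M]$ in the homology of the metabelian quotient of $\pi_1M$.

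On the quantum side we have Rozansky's 2-loop polynomial $\Theta_K$ [23, 20]. It is a Laurent polynomial on the torus $abc=1$, and it is determined by the Vassiliev invariants of $K$ (see Notation 1.6). The two sides are related as follows.

**Theorem 0.4:** *Let $a,b,c$ be roots of $\Delta$ with $abc=1$. Then $\Theta_K(a,b,c)\neq0$ if and only if $H_a,H_b,H_c$ are one-dimensional and $\mu$ is nonzero both on $H_a\otimes H_b\otimes H_c$ and on $H_{1/a}\otimes H_{1/b}\otimes H_{1/c}$.*

**Theorem 0.5:** *If $K$ is homotopy-ribbon, then there is a factorization $\Delta(t)\doteq g(t)g(t^{-1})$ over $\mathbb Q$ such that $\Theta_K(a,b,c)=0$ whenever $a,b,c$ are roots of $g$ with $abc=1$.*

(0.6) Both statements continue to higher loops. Theorem 2.5 expresses a leading pole in every loop order through $\mu$. Theorem 3.6 gives a condition on ribbon knots in loop order $d-1$ for each suitable relation $a_0\cdots a_{d-1}=1$ among the roots of $g$. Such relations are common, since for a fibered knot the product of all the roots of $g$ is $\pm1$.

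(0.7) Two things are not proved here. First, we do not know whether our conditions hold for all slice knots (see Remark 3.2). Second, we do not decide whether some Vassiliev invariant takes different values on a knot and its inverse. For that problem see Kuperberg [13, 14] and Moskovich and Ohtsuki [17]. Theorem 0.2(b) uses only quantum $sl_N$ invariants, which never do so. The point is that invertibility forces a relation among them.

(0.8) Our main tool is the rational form of the Kontsevich integral, due to Kricker [12] and to Garoufalidis and Kricker [6]. Its variation under clasper surgery was computed by Garoufalidis and Rozansky [8]. Theorem 0.4 has two models. Habegger and Masbaum [9] identified the tree part of the Kontsevich integral of a string link with Milnor's invariants. Lescop [15] showed that her extension of the Casson invariant is essentially the square of the triple cup product when $b_1=3$. Metabelian quotients were used to prove noninvertibility by Hartley [11].

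(0.9) The vanishing of $\mu$ which we use for homotopy-ribbon knots is a rational form of an obstruction of Park and Powell [22]. What is new is that Vassiliev invariants see it. Bar-Natan and van der Veen [3] have expressed the hope that their rapidly computable invariant $\theta$, conjecturally the 2-loop polynomial, says something about ribbon knots. For ribbon links with several components, Eisermann [4] found a restriction on the Jones polynomial. In the opposite direction, Garoufalidis and Levine [7] showed that surgery on claspers with loops preserves the concordance class.

(0.10) Section 1 recalls the loop expansion and extracts rational functions from it. Section 2 identifies its cubic term with $\mu$. No explicit formula for either is needed: their difference depends only on linking numbers, and it changes sign under an operation which preserves linking numbers. Section 3 treats ribbon knots, and Section 4 treats invertibility.

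## 1. THE LOOP EXPANSION

(1.1) We use unitrivalent diagrams over $\mathbb Q$ modulo AS and IHX, as in [1]. The degree of a diagram is half its number of vertices. After symmetrization, the Kontsevich integral of a zero-framed knot is the exponential, under disjoint union, of a series of connected diagrams. Let $Z_\ell(K)$ be the part of this series with first Betti number $\ell$. Its coefficients are rational Vassiliev invariants.

**Notation 1.2:** Let $O\subset S^3$ be an unknot, $V$ its exterior, and $\tilde V$ the universal cover of $V$, with deck transformation $t$. A *based link* is an oriented framed link $C=C_1\cup\dots\cup C_n\subset V$, with null-homotopic components, which meets a fixed ball $B_0$ adjacent to $\partial V$ in $n$ standard arcs, one on each component. Isotopies fix $B_0$.

A lift of $B_0$ selects a lift $\tilde C_i$ of each component. We call all the curves $t^k\tilde C_i$ *lifts*. Put
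$$W_{ij}(t)=\sum_k \operatorname{lk}(\tilde C_i,t^k\tilde C_j)\,t^k ,$$
using the framing for self-linking. Then $W(t^{-1})=W(t)^T$.

We call $C$ a *presentation* of $K$ if surgery on $C$ turns $(S^3,O)$ into $(S^3,K)$. Every knot has a presentation. The matrix $W$ then presents the Alexander module and the Blanchfield form, and $\det W=\pm\Delta$. In particular $W$ determines the S-equivalence class of $K$ [26].

(1.3) We recall the series attached to a based link in [12, 6]. Cut $V$ along a meridian disk through $B_0$, and open the components of $C$ in $B_0$. Take the Kontsevich integral of the resulting tangle, and reglue, marking each strand with $t^{\pm1}$ where it crosses the disk. One also inserts copies of the Kontsevich integral of the unknot and of its parallels; these factors equal $1$ modulo diagrams with loops. Push the marks onto the edges of the diagrams and symmetrize. The result is
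$$\exp\Big(\tfrac12\sum_{i,j}\big(\text{strut from $i$ to $j$ marked }W_{ij}\big)+r(C)\Big).$$
Here $r(C)$ is a series of connected diagrams, finite in each degree, each having a trivalent vertex. Legs are labelled by components and edges are marked by powers of $t$. For a tree, these data amount to a labelling of the legs by lifts, up to simultaneous translation.

We use four consequences of the standard properties of the Kontsevich integral of tangles.

(i) The tree terms of $r(C)$ are isotopy invariants of the based link. Indeed, moving part of the tangle across the disk does not change the reglued series.

(ii) The tree terms with all legs on a sublink are the tree terms of that sublink.

(iii) Reversing every component negates the terms shaped like a Y. Indeed, reversal multiplies a term with $k$ legs by $(-1)^k$. To make the arcs in $B_0$ standard again, we give the two feet of each arc a half twist and restore the framing. This inserts only chords with both ends on one lift, which do not affect trees with distinct labels [2]. A Y with two equal labels is zero.

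(iv) Suppose that we insert, inside a ball, a pure braid whose Kontsevich integral is $1+\tau+(\text{higher degree})$, where $\tau$ is a tree with at least three legs. Then $r(C)$ changes by $\pm\tau+(\text{higher degree})$. The legs of $\tau$ are labelled by the lifts passing through one lift of the ball.

**Theorem 1.4** (Kricker [12], Garoufalidis and Kricker [6])**:** *Let $C$ be a presentation of $K$ and let $\ell\ge2$. Join the legs of $\exp r(C)$ in pairs in all ways, marking the edge from a leg $i$ to a leg $j$ with $-(W^{-1})_{ij}$. Keep the connected graphs with first Betti number $\ell$. Substitute $t=e^h$, where $h^k$ stands for $k$ legs attached to an edge. The result is $Z_\ell(K)$, up to diagrams without legs.*

We call the terms of $r(C)$ *pieces*, and the new edges *joints*. No piece is a strut. Hence every edge of a resulting graph is either an inner edge of a piece or a single joint.

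**Proposition 1.5:** *Let $C$ be a presentation of a knot, let $d\geq3$, and let $x_0,\dots,x_{d-1}$ be integer combinations of lifts. There is a presentation $C'$ of a knot, with the same matrix $W$, such that*
$$r(C')=r(C)+\tau\big((t-1)x_0,x_1,\dots,x_{d-1}\big)+(\text{terms of degree}\ \geq d).$$
*Here $\tau$ is the planar comb with $d$ legs, extended multilinearly in its labels.*

*Proof:* By repetition it suffices to treat single lifts $x_j$, with either sign. Pull one strand of each lift into a common ball. Let $\beta$ be an iterated commutator of weight $d-1$ in the pure braid group of these strands, with leading term $\pm\tau$. Let $\sigma$ carry the strand $x_0$ once around $O$. Insert $\beta\sigma\beta^{-1}\sigma^{-1}$.

If $O$ is forgotten the link is unchanged, so surgery still gives $S^3$. Since $\beta$ is a commutator, $W$ is unchanged. For the appropriate direction of $\sigma$, the braid $\beta$ acts on $x_0,x_1,\dots$ and $\beta^{-1}$ acts on $tx_0,x_1,\dots$. Now apply (iv) twice. $\square$

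**Notation 1.6:** Let $\Gamma$ be a connected diagram with first Betti number $\ell$. At each trivalent vertex, either keep the cyclic order or reverse it at the cost of a sign, and thicken $\Gamma$ to an oriented surface. Keep the surfaces with $\ell+1$ boundary circles. Number these circles $0,\dots,\ell$ in all ways, and give each leg on circle $i$ the weight $h_i$. The signed sum of the products of weights is a polynomial in $h_0,\dots,h_\ell$. It respects AS and IHX, being a part of Bar-Natan's map to marked surfaces [1].

Applying this to $Z_\ell(K)$ gives a power series $P_\ell(K)$ whose coefficients are Vassiliev invariants. Put $t_i=e^{h_i}$. The next proposition shows that $P_\ell$ is a rational function of the $t_i$. Set
$$\Theta_K(t_0/t_1,\,t_1/t_2,\,t_2/t_0)=\Delta(t_0/t_1)\,\Delta(t_1/t_2)\,\Delta(t_2/t_0)\,P_2(K).$$
Other normalizations of the 2-loop polynomial differ from this by a nonzero factor and by a multiple of the product of the three $\Delta$'s. Neither change affects our statements.

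A *map* will mean a connected trivalent graph in the oriented 2-sphere, with its faces numbered $0,\dots,\ell$, up to orientation-preserving homeomorphism. A directed edge with face $i$ on its right and face $j$ on its left has *variable* $t_i/t_j$.

**Proposition 1.7:** *For $\ell\ge2$, the function $P_\ell(K)$ is a constant plus a finite sum. The sum runs over all maps, all choices of a set of edges to be joints, and all identifications of the remaining components with pieces. A piece contributes its coefficient, the sign comparing its cyclic orders with those of the map, and its marks. A joint contributes its entry of $-W^{-1}$. Each mark and each entry is evaluated at the variable of its edge.*

*Proof:* A leg attached to an edge may be thickened into either adjacent face, with opposite signs, so it contributes $h_i-h_j$. A mark $q(e^h)$ therefore contributes $q(t_i/t_j)$. The thickenings with $\ell+1$ boundary circles are the planar ones. Now apply Theorem 1.4. No symmetry factors occur, because a map with at least three numbered faces has no automorphisms. $\square$

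**Notation 1.8:** We regard $u\in\ker W(a)$ as a function on lifts, by $u(t^k\tilde C_i)=a^ku_i$. If the kernel has dimension at least two, then the adjugate of $W(a)$ is zero. If it has dimension one, we choose a generator $e_a$, and the adjugate is a nonzero multiple of $e_a\,e_{1/a}^T$. So at a simple root $a$ of $\Delta$, a joint has a simple pole. Up to a nonzero factor, its residue is obtained by cutting the joint and placing $e_a$ on one end and $e_{1/a}$ on the other.

Let $a_0,\dots,a_{d-1}$ be roots of $\det W$ with product $1$. Assume that no product of $k$ cyclically consecutive terms, with $2\le k\le d-2$, is a root. For $u_i\in\ker W(a_i)$ we define
$$m_C(u_0,\dots,u_{d-1})$$
by the sum of Proposition 1.7, taken now over trivalent trees in a disk with $d$ numbered leaves in cyclic order. Leaf $i$, directed outward, has variable $a_i$, and it contributes the value of $u_i$ on its label. The variables of the inner edges are then determined, and by assumption $W$ is invertible at each of them. Only pieces which are trees occur.

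For $d=3$ there are no inner edges. A term $\lambda\,\mathrm Y(I_1,I_2,I_3)$ of $r(C)$ contributes
$$\lambda\det\big(u(I_j),\,v(I_j),\,w(I_j)\big)_{j=1,2,3}\tag{1.9}$$
to $m_C(u,v,w)$.

## 2. CUP PRODUCTS

(2.1) For any based link $C$, let $M_C$ be the result of surgery on $C$ and zero surgery on $O$. If $C$ presents $K$, then $M_C=M$. The first homology of the infinite cyclic cover $\tilde M_C$ is generated by the meridians of the lifts, with relations given by their linking numbers. For $a\ne1$ this identifies $\ker W(a)$ with $H^1(M_C;\mathbb C_a)$. The vector $u$ corresponds to a closed 1-form on $\tilde M_C$ which satisfies $t^*u=au$ and has period $u(I)$ on the meridian of the lift $I$.

When $abc=1$, the product of three such forms descends to $M_C$. We write its integral as $\mu_C(u,v,w)$.

A *delta move* inserts the commutator of two standard generators of the pure braid group on three strands [18]. We make such moves outside $B_0$ and keep all framings, so they preserve $W$.

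**Lemma 2.2:** *There is a universal sign $\varepsilon$ such that $m_C(u,v,w)-\varepsilon\mu_C(u,v,w)$ is unchanged by delta moves.*

*Proof:* Let the move involve the lifts $I_1,I_2,I_3$. By (iv), $m_C$ changes by plus or minus the determinant in (1.9).

The manifold $M_C$ changes by a Borromean surgery [16, 10]. A genus three handlebody $A$, whose cores are meridians of the three strands, is replaced by a handlebody $A'$. The inclusions of the common boundary into $A$ and $A'$ have the same kernel on $H_1$. Moreover $A'\cup -A$ is a 3-torus, in which the cores form a basis of $H_1$.

The handlebody $A$ lifts to the cover, so near $A$ our forms are ordinary closed forms. By the equality of kernels they extend from a collar of $\partial A$ over $A'$. The change in $\mu_C$ is therefore the integral of $u\wedge v\wedge w$ over the 3-torus. This is plus or minus the same determinant.

Both signs are determined by the local model of the move, and both change when a strand is reversed. Their ratio is the required $\varepsilon$. $\square$

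**Lemma 2.3:** *Two based links with the same matrix $W$ are related by delta moves and isotopy.*

*Proof:* This is the argument of Murakami and Nakanishi [18], carried out in $V$. The links are homotopic relative to $B_0$. So the second is obtained from the first by adding clasps along disjoint arcs. Delta moves allow one to pass such an arc through any strand or arc, to slide the feet of arcs past each other, and to add full twists to an arc (see also [10, §4]). Hence a clasp matters only through its sign and the homotopy class of its arc, and two clasps with the same class and opposite signs cancel.

Since $\tilde V$ is simply connected, the class of an arc is the unordered pair $\{I,J\}$ of lifts which it joins, up to translation. A clasp with $I=J$ can be made local and removed. For $I\neq J$, the signed number of clasps of class $\{I,J\}$ is the difference between the two values of $\operatorname{lk}(I,J)$. This difference is zero. $\square$

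**Proposition 2.4:** *For every based link, $m_C(u,v,w)=\varepsilon\mu_C(u,v,w)$.*

*Proof:* Let $\bar C$ be $C$ with all components reversed. It has the same matrix $W$. By (i) and the two lemmas,
$$m_{\bar C}-\varepsilon\mu_{\bar C}=m_C-\varepsilon\mu_C .$$
By (iii), $m_{\bar C}=-m_C$. The manifolds $M_{\bar C}$ and $M_C$ are the same, but all meridians are reversed, so the class attached to each kernel vector changes sign. Hence $\mu_{\bar C}=(-1)^3\mu_C$. The difference $m_C-\varepsilon\mu_C$ thus equals its own negative. $\square$

**Theorem 2.5:** *Let $\ell\geq2$, and let $s_0,\dots,s_\ell$ be nonzero complex numbers such that no ratio $s_i/s_j$ is a multiple root of $\Delta$. Put $t_i=s_ie^{z_i}$, and expand $P_\ell(K)$ in homogeneous rational functions of the $z_i$. All terms have degree at least $3-3\ell$.*

*The term of degree $3-3\ell$ is a sum over the maps in which $s_i/s_j$ is a root of $\Delta$ whenever faces $i$ and $j$ share an edge. Such a map contributes*
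$$\prod_{\text{vertices}}\mu\big(e_{s_i/s_j},e_{s_j/s_k},e_{s_k/s_i}\big)\ \prod_{\text{edges}}\frac{\kappa_{ij}}{z_i-z_j}.$$
*Here $i,j,k$ are the faces around a vertex in counterclockwise order, and $\kappa_{ij}\neq0$ is defined by $\operatorname{Res}_{z=0}\big(-W^{-1}(ae^z)\big)=\kappa_{ij}\,e_ae_{1/a}^T$ with $a=s_i/s_j$.*

*Proof:* A map has $3\ell-3$ edges. In Proposition 1.7 an edge has at most a simple pole, and it has one only if it is a joint. So the lowest degree occurs when all edges are joints, which means that all pieces are Y's. Take the residue on each edge and apply Proposition 2.4. The sign $\varepsilon$ disappears because the number of vertices is even. $\square$

(2.6) *Proof of Theorem 0.4:* The maps with three faces are one theta graph and some dumbbells. In each, two distinct faces share at most one edge. An edge with the same face on both sides has variable $1$, which is not a root of $\Delta$. So each term of $\Theta_K$ is a Laurent polynomial, and it vanishes at $(a,b,c)$ unless the map is the theta graph and all three edges are joints.

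In that case each edge carries the adjugate of $W$, up to sign. By Notation 1.8, $\Theta_K(a,b,c)=0$ if one of the three kernels has dimension at least two. Otherwise Proposition 2.4 gives
$$\Theta_K(a,b,c)=\kappa\;\mu(e_a,e_b,e_c)\;\mu(e_{1/c},e_{1/b},e_{1/a}),\qquad\kappa\neq0.\quad\square$$

## 3. RIBBON KNOTS

(3.1) *Proof of Theorem 0.5:* Let $E$ be the exterior of a homotopy-ribbon disk, so that $\partial E=M$. Let $g$ be the order of the image of $H_1(\tilde M;\mathbb Q)\to H_1(\tilde E;\mathbb Q)$. The duality argument behind the Fox–Milnor theorem gives $\Delta\doteq g(t)g(t^{-1})$. In our case the map is onto.

For each root $a$ of $g$ there is therefore a nonzero functional $u:H_1(\tilde E)\to\mathbb C$ with $u\circ t=au$, and it remains nonzero on $H_1(\tilde M)$. So some nonzero class in $H_a$ extends over $E$.

Now let $a,b,c$ be roots of $g$ with product $1$. If $H_a,H_b,H_c$ are one-dimensional, then all their classes extend over $E$. Their cup product then vanishes, because $[M]=0$ in $H_3(E)$. Whatever the dimensions, Theorem 0.4 gives $\Theta_K(a,b,c)=0$. $\square$

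**Remark 3.2:** The same proof works for any slice disk for which $t$ acts semisimply on $H_1(\tilde E;\mathbb Q)$. For a general slice disk, an eigenfunctional on the image need not extend to an eigenfunctional on the whole module, and the proof stops there.

**Notation 3.3:** A *cycle* for $\Delta$ is a sequence $\mathbf a=(a_0,\dots,a_{d-1})$ of simple roots, with $d\ge3$ and product $1$, such that no product of $k$ cyclically consecutive terms is a root for $2\le k\le d-2$. Indices are taken modulo $d$. The *inverse cycle* is $\bar{\mathbf a}=(1/a_{d-1},\dots,1/a_0)$. We write $m_C(\mathbf a)=m_C(e_{a_0},\dots,e_{a_{d-1}})$.

Choose $s_i$ with $s_i/s_{i+1}=a_i$. Put $t_i=s_ie^{z_i}$ and $y_i=z_i-z_{i+1}$, so that $\sum y_i=0$. Near the origin, $P_{d-1}(K)$ is a meromorphic function of the $y_i$ with poles only on the hyperplanes $y_i=0$.

Let $F$ be any germ of this kind. Expand it in the variables $y_i$ with $i\neq k-1$, in the region where $y_k$ is much larger than the others. Let $R_k(F)$ be the coefficient of $\prod_{i\ne k-1}y_i^{-1}$. Define
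$$c(F)=\sum_{k}R_k\big((z_{k+1}-z_0)F\big),\qquad c_K(\mathbf a)=c\big(P_{d-1}(K)\big).$$
The number $c_K(\mathbf a)$ is determined by the Vassiliev invariants of $K$.

**Lemma 3.4:**
(a) *If $f$ is holomorphic, then $c(f/y_0\cdots y_{d-1})=f(0)$.*

(b) *Suppose that $F$ has no pole on $y_j=0$. Suppose also that it has at most a simple pole on $y_{j+1}=0$, or else no pole on a second of the hyperplanes. Then $c(F)=0$.*

*Proof:* (a) To compute $R_k$ we may set $y_i=0$ for $i\neq k-1,k$ after removing these simple poles. Then $y_{k-1}=-y_k$, and all the $z_i$ other than $z_k$ coincide. So the factor $z_{k+1}-z_0$ vanishes unless $k=0$. For $k=0$ it equals $-y_0$, and we are left with the residue of $f/y_0$.

(b) Let $G$ be a germ with no pole on $y_j=0$. It is a Laurent series in the $y_i$ with $i\neq j$. Let $\operatorname{Res}G$ be its coefficient of $\prod_{i\neq j}y_i^{-1}$. By definition $R_{j+1}(G)=\operatorname{Res}G$. Substituting $y_{j-1}=-y_j-\cdots$ gives $R_j(G)=-\operatorname{Res}G$. For every other $k$ no negative power of $y_j$ occurs, so $R_k(G)=0$. Hence
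$$c(F)=\operatorname{Res}\big((z_{j+2}-z_{j+1})F\big)=-\operatorname{Res}(y_{j+1}F).$$
This vanishes under either hypothesis. $\square$

**Proposition 3.5:** *For any presentation $C$ of $K$ and any cycle $\mathbf a$, we have $c_K(\mathbf a)=\kappa\,m_C(\mathbf a)\,m_C(\bar{\mathbf a})$ with $\kappa\neq0$.*

*Proof:* Consider a term of Proposition 1.7. Let $n_i$ be the number of its joints between faces $i$ and $i+1$. Its pole on $y_i=0$ has order at most $n_i$.

Suppose that $n_i\geq2$. Draw a simple closed curve through faces $i$ and $i+1$ which crosses two of these joints. Each side contains a nonempty trivalent graph with two free ends, hence a loop, hence a whole face. So the curve separates two consecutive faces in the list $i+2,\dots,i-1$. It follows that $n_j=0$ for some $j\notin\{i-1,i,i+1\}$.

Consequently, if no $n_j$ is zero then all equal $1$. If exactly one $n_j$ is zero, then $n_{j+1}=1$. By Lemma 3.4(b), only the terms with all $n_i=1$ contribute to $c_K(\mathbf a)$.

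For such a term, draw a simple closed curve through all the faces, crossing these $d$ joints. In the dual triangulation it bounds two polygons without interior vertices. So it cuts the map into two planar trees with $d$ leaves. Conversely, each pair of such trees arises exactly once. Lemma 3.4(a) and Notation 1.8 now give the formula. $\square$

**Theorem 3.6:** *If $K$ is ribbon, then there is a factorization $\Delta(t)\doteq g(t)g(t^{-1})$ such that $c_K(\mathbf a)=0$ for every cycle $\mathbf a$ consisting of roots of $g$.*

*Proof:* The exterior of a ribbon disk has a Kirby diagram with $n+1$ dotted circles, whose meridians are meridians of the disk, and with $n$ attaching circles of 2-handles. Slide one dotted circle over all the others, and call the result $O$. Then each attaching circle has linking number zero with $O$, and the meridian of $O$ is still a meridian of the disk. Let $C'$ consist of the other dotted circles, with framing zero, and let $C''$ consist of the attaching circles. Then $C=C'\cup C''$ is a presentation of $K$.

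Since $O\cup C'$ is an unlink, we can base $C$ so that $C'$ is a trivial based link. By (ii), every tree in $r(C)$ has a leg on $C''$. Also
$$W=\begin{pmatrix}0&B(t^{-1})^T\\ B(t)&*\end{pmatrix},\qquad W^{-1}=\begin{pmatrix}*&*\\ *&0\end{pmatrix}.$$
Put $g=\det B$. If a root $a$ of $g$ is a simple root of $\Delta$, then $e_a$ vanishes on the lifts of $C''$.

Let $\mathbf a$ be a cycle of roots of $g$, and consider a nonzero term of $m_C(\mathbf a)$. It is a tree with $k$ pieces and $k-1$ joints, for some $k$. Each piece has a leg on $C''$. That leg is not a leaf of the tree, so it lies on a joint. But the form of $W^{-1}$ shows that a joint has at most one end on $C''$. This gives $k\le k-1$, which is absurd. Hence $m_C(\mathbf a)=0$, and Proposition 3.5 applies. $\square$

**Theorem 3.7:** *Let $g\in\mathbb Z[t]$ be irreducible, with $g(1)=\pm1$ and with no root in common with $g(t^{-1})$. Let $\mathbf a$ be a cycle for $g(t)g(t^{-1})$ consisting of distinct roots of $g$. Then there is a knot $K$, S-equivalent to a ribbon knot, with $\Delta\doteq g(t)g(t^{-1})$ and $c_K(\mathbf a)\ne0$. No ribbon knot has the same rational Vassiliev invariants as $K$.*

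*Proof:* By Terasaka [25] there is a ribbon knot with this polynomial. Let $C$ be a presentation of it, and choose lifts $I_j$ with $e_{a_j}(I_j)\neq0$. Apply Proposition 1.5 with $x_j=t^{k_j}I_j$.

Only trees of degree at most $d-1$ enter $m_C(\mathbf a)$. So this number changes by the value of the new comb alone, which has the form
$$\sum_{\pi}\lambda_\pi\prod_j a_{\pi(j)}^{k_j}.$$
Here $\pi$ runs over permutations, the $\lambda_\pi$ do not depend on the $k_j$, and
$$\lambda_{\rm id}=\pm(a_0-1)\prod_j e_{a_j}(I_j)\neq0 .$$
Distinct characters of $\mathbb Z^d$ are linearly independent, so the change is nonzero for some choice of the $k_j$.

In the same way, some modification changes $m_C(\bar{\mathbf a})$. The effects of successive modifications add. Repeating these two suitably, we make both $m_C(\mathbf a)$ and $m_C(\bar{\mathbf a})$ nonzero. The resulting knot $K$ has the same matrix $W$ as the ribbon knot, and by Proposition 3.5 both $c_K(\mathbf a)$ and $c_K(\bar{\mathbf a})$ are nonzero.

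A knot with the same Vassiliev invariants has the same Alexander polynomial and the same two numbers. If it were ribbon, the factor in Theorem 3.6 would be $g(t)$ or $g(t^{-1})$, and one of the numbers would vanish. $\square$

(3.8) *Proof of Theorem 0.2(a):* Take $g=t^3-t-1$. Its roots $a,b,c$ have product $1$ and form a cycle. For the knot of Theorem 3.7, Proposition 2.4 shows that both cup products in Theorem 0.4 are nonzero. So $\Theta_K$ is nonzero at $(a,b,c)$ and at $(1/a,1/b,1/c)$. By Theorem 0.5, no homotopy-ribbon knot has the same $\Delta$ and $\Theta$. $\square$

**Example 3.9:** Let $d\geq3$ be odd and let $g=t^d-t-1$. The product of the roots is $1$, and the Galois group is the full symmetric group [21]. A multiplicative relation among the roots with unequal exponents would make all their ratios roots of unity. All roots would then have modulus $1$, which is false.

So the $d$ roots form a cycle, and there is no shorter cycle of roots of $g$. For this polynomial the conditions of Theorem 3.6 are empty below loop order $d-1$, and in that order they are a real restriction.

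## 4. INVERTIBLE KNOTS

**Theorem 4.1:** *Let $K$ be invertible, and let $s_0,\dots,s_3$ be such that every ratio $s_i/s_j$ with $i\ne j$ is a simple root of $\Delta$. Suppose that $\Theta_K(s_i/s_j,s_j/s_k,s_k/s_i)=0$ for all distinct $i,j,k$. Then the expansion of $P_3(K)$ at $(s_0,\dots,s_3)$ has no term of degree $-6$.*

*Proof:* An inversion of $K$ induces a homeomorphism of $M$ which inverts the meridian class. It gives isomorphisms $H_a\cong H_{1/a}$ preserving $\mu$. So the two cup products in Theorem 0.4 vanish together.

By hypothesis one of the two vanishes for each $i,j,k$, and therefore both do. Every vertex factor in Theorem 2.5 is then zero. $\square$

(4.2) *Proof of Theorem 0.2(b):* Take $(s_0,s_1,s_2,s_3)=(12,14,15,16)$. The twelve ratios $s_i/s_j$ are distinct. They are the numbers $\big((n+1)/n\big)^{\pm1}$ for $n=3,4,6,7,14,15$. Let $K_0$ be the connected sum of six knots with Alexander polynomials
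$$(nt-n-1)\big((n+1)t-n\big),$$
one for each of these $n$. The twelve ratios are the roots of its Alexander polynomial, and they are simple.

We claim that $\mu=0$ for $K_0$. The exteriors of the six summands lie disjointly in $M$, and their boundary tori are acyclic with coefficients in $\mathbb C_a$ for $a\neq1$. So each $e_a$ is represented by a form supported in the exterior of one summand. Classes from different summands have product zero, and no three roots from a single summand have product $1$. This proves the claim.

The sets $\{s_i/s_j,s_j/s_k,s_k/s_i\}$ form eight distinct *triples*, in four inverse pairs. There are two tetrahedral maps. The vertices of one, $T$, use one triple from each pair, and the vertices of its mirror image use the other four.

Fix a presentation of $K_0$. The functions $e_a$ are linearly independent and may be taken rational. So there are integer combinations of lifts $x_a$ such that $e_b(x_a)\neq0$ exactly when $b=a$. For each of the four triples $\{a,b,c\}$ of $T$, apply Proposition 1.5 to $x_a,x_b,x_c$. Call the resulting knot $K$. By (1.9) and Proposition 2.4, its cup product is nonzero on the four triples of $T$ and zero on their inverses.

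By Theorem 0.4, $\Theta_K$ vanishes on all eight triples. Now apply Theorem 2.5 with $\ell=3$. A map with a separating edge does not contribute, since $1$ is not a root. Every other map is tetrahedral or contains a bigon. The two vertices of a bigon use inverse triples, so a map with a bigon contributes zero. So does the mirror image of $T$. The map $T$ itself contributes a nonzero multiple of
$$\prod_{i<j}(z_i-z_j)^{-1}.$$
Thus $P_3(K)$ has a nonzero term of degree $-6$.

Any knot with the same rational Vassiliev invariants as $K$ has the same $\Delta$, $\Theta$ and $P_3$. By Theorem 4.1 it is not invertible. $\square$

**Remark 4.3:** Infinitely many invariants are needed in Theorem 0.2(b), unless some rational Vassiliev invariant separates $K$ from its inverse $K^r$. Suppose that none does, and let $v$ be a rational Vassiliev invariant which vanishes on all invertible knots. The connected sum of $2k$ copies of $K$ has the same invariants as the sum of $k$ copies of $K\#K^r$, which is invertible. The value of $v$ on the sum of $k$ copies of $K$ is a polynomial in $k$, and it vanishes for all even $k$. Hence $v(K)=0$.
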